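\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\ind}{{\bf 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\osc}{\operatorname{osc}}

\title{Poisson geodesics are almost diffusive in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a marked Poisson point process on $\R\times\R^d$, a geodesic is a directed path that maximizes the sum of its marks minus its kinetic energy. We prove that the fluctuation and wandering exponents of this last passage model satisfy $\chi\le d^{-\alpha}$ and $\xi\le\frac12(1+d^{-\alpha})$, for any $\alpha<1/5$ and all large $d$. In particular, $\chi$ tends to $0$ as the dimension grows. No curvature or scaling hypothesis is made. The proof is an induction on scales, in which the environment is sheared in a random direction. We then obtain the same bounds for the KPZ equation with spatially smoothed noise of arbitrary strength. As an application, no infinite branch of the geodesic tree strays from its asymptotic line by much more than a random walk would.
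\hfill $\Box$
\end{abstract}

\noindent Keywords: Stochastic geometry; Last passage percolation; KPZ exponents; Geodesic tree.\\
\noindent AMS Classification: 60D05, 60K35, 60H15

\section{Introduction}

Let $N$ be a Poisson point process (PPP) with intensity $1$ on $\R\times\R^d$, whose points carry independent exponential marks with mean $1$. Points are written $(t,x)$, and $t$ is called the abscissa. Thus $d$ is the number of \textit{transversal} dimensions. The origin is denoted by $O$.

There are two classical ways of drawing directed paths through $N$. In the Directed Spanning Forest (DSF) of Baccelli and Bordenave \cite{BB}, one moves to the nearest point with a larger abscissa. In last passage percolation, one optimizes the whole path at once. Coupier and Tran \cite{CT} stressed this difference between a local and a global rule when they proved that the planar DSF is a tree. The paths of the DSF are now known to behave like random walks, in the plane \cite{CSST} and beyond \cite{GS}. This paper is about the global rule.

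For a path $\gamma:[a,b]\to\R^d$, identified with its graph, put $\|\gamma\|^2=\int_a^b|\gamma'(t)|^2dt$. Its \textit{energy} is $\frac12\|\gamma\|^2$ and its \textit{gain} is
$$
H(\gamma)=\big(\mbox{sum of the marks met by $\gamma$ at abscissas in }(a,b]\big)-\tfrac12\|\gamma\|^2 .
$$
This is a marked version of the action that Bakhtin, Cator and Khanin \cite{BCK} studied for $d=1$. Two given points are almost surely (a.s.) joined by a unique path of maximal gain, the \textit{geodesic}. It is polygonal, with vertices in $N$. Let $\gamma_T$ be the geodesic from $O$ to $(T,0)$ and let $L_T$ be its gain. One expects $L_T$ to fluctuate by $T^{\chi}$ and $\gamma_T$ to wander by $T^{\xi}$, where $\chi$ and $\xi$ are the Kardar--Parisi--Zhang (KPZ) exponents \cite{KPZ}. For $d=1$ the predicted values are $1/3$ and $2/3$, far from the behaviour of a random walk. Does this effect of the optimization fade away in high dimension? We prove that it does.

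\begin{theorem}
\label{th1}
For every $\alpha\in(0,1/5)$ there is $d_0=d_0(\alpha)$ with the following property. Let $d\ge d_0$ and $\eps=d^{-\alpha}$. There is $g>0$ such that, for every $p$ and as $T\to\infty$,
$$
\P\big(|L_T-gT|>T^{\eps}\big)+\P\Big(\max_{0\le t\le T}|\gamma_T(t)|>T^{(1+\eps)/2}\Big)=O(T^{-p}) .
$$
Moreover $\Var L_T=O(T^{2\eps})$.
\end{theorem}

\noindent
The dimension is fixed while $T$ tends to infinity. In terms of exponents, the theorem reads
$$
\chi\le d^{-1/5+o(1)}\qquad\mbox{and}\qquad\xi\le\tfrac12+d^{-1/5+o(1)} .
$$

The values $1/3$ and $2/3$ have been established for solvable planar models \cite{BDJ,J}. For large $d$, physicists disagree. Some predict that $\chi=0$ above a finite dimension. Others predict a decay of order $1/d$, as in the formula $\chi=1/(d+2)$ of Kim and Kosterlitz \cite{KK}. See \cite{A} for a summary. Both predictions imply $\chi\to0$, but the rigorous upper bounds do not improve with the dimension. The classical ones are $\chi\le1/2$ and $\xi\le3/4$, for first passage percolation \cite{K,HN} as for directed polymers \cite{M,CY}. Benjamini, Kalai and Schramm \cite{BKS} gained a logarithm in the variance. Recently, Basu, Sidoravicius and Sly \cite{BSS} and Armstrong and Bou-Rabee \cite{AB} obtained $\chi\le1/2-c$ for some $c>0$ in rotationally invariant first passage models, the latter in every dimension. For $d\ge3$, bounded fluctuations are known in the weak disorder phase of polymers and of the KPZ equation (see e.g.\ \cite{MSZ}), but this phase requires a weak noise. We know of no earlier bound on $\chi$ that tends to $0$ with $d$ at zero temperature, or for noise of arbitrary strength.

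Our strategy uses the dimension in one place. A crude concentration estimate for the gain, in which a factor $e^{o(d)}$ may be lost, already bounds the Euclidean size of the displacements of the geodesic with an almost sharp constant. After projection on a random direction, this gives a sharp Gaussian bound. We then shear the environment in that direction. With reasonable probability the two geodesics separate over some interval, and the noise in that interval can be discarded. Repeating this operation removes the factor that was lost, and the length of the paths can be doubled. The comparison of a geodesic with a displaced copy goes back to Chatterjee's proof of $\chi\le2\xi-1$ \cite{C}. Bounds on the wandering by shear invariance appear in \cite{M,CY}, and inductions on scales are also the basis of \cite{BSS,AB}.

Section \ref{s21} states the key result (Lemma \ref{key}) and deduces Theorem \ref{th1} from it. The key lemma is proved in Section \ref{s22}. In Section \ref{s3} we apply it to the KPZ equation (Theorem \ref{thKPZ}). In Section \ref{s4}, Theorem \ref{th1} is used to control all the directed infinite branches of the geodesic tree (Theorem \ref{thtree}).

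\section{Proof of Theorem \ref{th1}}

\subsection{The gain is concentrated for all boundary conditions}
\label{s21}

From now on, a \textit{slot} is a set $(i,i+1]$ with $i\in\Z$, and \textit{intervals} of abscissas have integer ends unless stated otherwise. The marked configuration is denoted by $\omega$.

Fix an integer $k\ge1$. The truncated gain $H^k$ is defined as $H$, except that in each slot only the $k$ largest marks met by the path are counted. Given an interval $I=[a,b]$ and a real function $\Phi$ on a finite nonempty subset of $\R^d\times\R^d$, consider
$$
F(\omega)=\max_\gamma\big\{\Phi(\gamma(a),\gamma(b))+H^k(\gamma)\big\},
$$
where the pair of endpoints ranges over the domain of $\Phi$. We call $F$ a \textit{passage value} over $I$, and a measurably chosen maximizer \textit{the path of $\omega$}. The quantity on which the induction runs is
$$
\Psi_n(\lambda)=\sup_F\ \log\E\,e^{\lambda(F-\E F)},\qquad\lambda>0,
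$$
the supremum being over all passage values over intervals of length at most $n$.

A \textit{shear} is a continuous piecewise linear map $f:I\to\R^d$ that vanishes at both ends of $I$. We write $\langle\gamma,f\rangle=\int f'\cdot d\gamma$, and $\omega^f$ for the image of $\omega$ under $(t,x)\mapsto(t,x-f(t))$. This transformation acts slot by slot and preserves the law of $\omega$. If $J$ is a union of slots, two configurations are \textit{$J$-coupled} when they coincide over $J$ and are independent elsewhere. The symbol $\E^J$ denotes integration over the part of $\omega$ above $J$ only.

The next lemma lists all that we shall use about the model. The conditional expectation in (A) is superfluous here, but it will be needed in Section \ref{s3}.

\begin{lemma}
\label{prop}
Let $F$ be a passage value over $I$, $\gamma$ the path of $\omega$, $f$ a shear and $\theta\in(0,1]$.
\begin{itemize}
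\item[(A)] $\E\big[e^{\theta(\langle\gamma,f\rangle-\|f\|^2/2)}\,\big|\,\omega\big]\le e^{\theta(F(\omega^f)-F(\omega))}$.
\item[(B)] If $J\subset I$ is an interval of length at most $\ell$, then $\log\E^Je^{\lambda F}\le\lambda\E^JF+\Psi_\ell(\lambda)$.
\item[(C)] $F$ has the law of $\varphi(\zeta)$, with $\zeta$ standard Gaussian and $\varphi$ convex and nondecreasing.
\item[(D)] Let $B\subset I$ be an interval. Let $(\omega,\omega')$ be $J$-coupled and $(\omega,\omega'')$ be $(J\setminus B)$-coupled. Let $\tilde\gamma$ and $\gamma'$ be the paths of $\omega^f$ and $\omega'$, and let $S_B$ be the event that $|\tilde\gamma+f-\gamma'|>2$ throughout $B$. Then
$$
\E\big[e^{\theta F(\omega^f)+\theta F(\omega')}\ind_{S_B}\big]\le\E\big[e^{\theta F(\omega^f)+\theta F(\omega'')}\big].
$$
\item[(E)] $\Psi_1(1/\sigma)\le1$ for some $\sigma\ge1$. Here one can take $\sigma=4k$.
\end{itemize}
\end{lemma}

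\noindent
In (D) and below, a prime on $\gamma$ indicates a second copy, not a derivative. We can now state the key result, whose proof uses only (A)--(E).

\begin{lemma}
\label{key}
Let $\alpha\in(0,1/5)$, $d\ge d_0(\alpha)$ and $\eps=d^{-\alpha}$. There is $c=c(d,\alpha)\in(0,1]$ such that
$$
\Psi_n\big(c\,\sigma^{-1}n^{-3\eps/4}\big)\le1\qquad\mbox{for all }n\ge1 .
$$
\end{lemma}

We record three consequences of Lemma \ref{prop}. Let $\psi(\lambda)=\log\E e^{\lambda(F-\E F)}$. The first one is
\begin{equation}
\label{quad}
\psi(s\lambda)\le s^2\psi(\lambda)\qquad(0\le s\le1),
\end{equation}
a case of the Gaussian convexity observed by Chen \cite{Ch}. Indeed, if $\varphi$ is bounded below, the Bou\'e--Dupuis formula (see \cite{L}) gives
$$
\psi(\lambda)=\sup_w\ \E\Big[\lambda\Big(\varphi\big(\mathsf B_1+\textstyle\int_0^1w\big)-\varphi(\mathsf B_1)\Big)-\frac12\int_0^1w^2\Big],
$$
where $\mathsf B$ is a Brownian motion and $w$ is adapted and square integrable. Replacing $(\lambda,w)$ by $(s\lambda,sw)$ and using the convexity of $\varphi$ yields \eqref{quad}. A general $\varphi$ is approximated by $\max(\varphi,-j)$.

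Next, suppose $\psi(\lambda)\le1$ and $\E F=0$. Letting $s\to0$ in \eqref{quad} gives $\Var F\le2/\lambda^2$, so the median $\varphi(0)$ is at least $-\sqrt2/\lambda$. Since $-\varphi(-\zeta)\le\varphi(\zeta)-2\varphi(0)$, we get
\begin{equation}
\label{lower}
\psi(\lambda)\le1\quad\Longrightarrow\quad\E e^{-\lambda(F-\E F)}\le e^4 .
\end{equation}

Finally, for $\lambda\in(0,1]$ with $\psi(\lambda)<\infty$, let $\Q_\lambda$ be the probability with density $e^{\lambda F}/\E e^{\lambda F}$. Since $\omega^f$ has the law of $\omega$, property (A) gives, for every shear,
\begin{equation}
\label{subg}
\Q_\lambda\big[e^{\langle\gamma,f\rangle}\big]\le e^{\|f\|^2/(2\lambda)} .
\end{equation}

The truncation is removed by the following estimate. A probability is called \textit{negligible} if it decays faster than every power of the length of the path. Constants $c,C$ may depend on $d$ and $\alpha$.

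\begin{lemma}
\label{trunc}
Let $R_n$ be the sum of the marks on $\gamma_n$. Then $\E e^{R_n/4}\le2e^{Cn}$. The probability that $\gamma_n$ meets $\lceil\log n\rceil$ points of $N$ in a single slot is negligible.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th1}]
First let $T=n$ be an integer. Take $k=\lceil\log n\rceil$, and let $F$ be the passage value from $O$ to $(n,0)$ with $\Phi=0$. By Lemma \ref{trunc}, $F=L_n$ and $\gamma=\gamma_n$ outside an event of negligible probability. As $0\le F\le L_n\le R_n$, we also have $\E L_n-\E F\to0$.

Put $\lambda=c\,n^{-3\eps/4}/(4k)$, so that $\psi(\lambda)\le1$ by Lemma \ref{key}. Together with \eqref{lower}, this shows that
\begin{equation}
\label{conc}
\P\big(|L_T-\E L_T|>T^{7\eps/8}\big)\mbox{ is negligible.}
\end{equation}
Since $\gamma(0)=\gamma(n)=0$, each coordinate of $\gamma(t)-\gamma(s)$ is of the form $\langle\gamma,f\rangle$ with $\|f\|^2\le|t-s|$. By \eqref{subg} and dyadic chaining, the event $A_x=\{\max|\gamma|>x\sqrt{n/\lambda}\}$ has $\Q_\lambda(A_x)\le Ce^{-cx^2}$. By the Cauchy--Schwarz inequality and \eqref{lower},
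\begin{equation}
\label{wander}
\P(A_x)^2\le\E\big[e^{-\lambda(F-\E F)}\big]\,\E\big[e^{\lambda(F-\E F)}\ind_{A_x}\big]\le e^5\,Ce^{-cx^2}.
\end{equation}
The choice $x=n^{\eps/16}$ gives the announced bound on $\gamma_n$.

The map $(t,x)\mapsto(\rho t,\sqrt\rho\,x)$ preserves energies and only changes the intensity of $N$. The proofs of Lemmas \ref{prop} and \ref{trunc} are uniform over intensities in a compact subset of $(0,\infty)$. Hence \eqref{conc} and the bound on $\gamma_T$ hold for real $T$ as well.

It remains to locate $m(T)=\E L_T$. This function is positive, superadditive and $O(T)$. Hence $g=\lim m(T)/T$ belongs to $(0,\infty)$ and $m(T)\le gT$. Let $z\in\Z^d$ be closest to $\gamma_{2T-2}(T-1)$. Extending each half of $\gamma_{2T-2}$ by a segment of duration $1$ gives
$$
L_{2T-2}\le L\big(O\to(T,z)\big)+L\big((T-2,z)\to(2T-2,0)\big)+d/4,
$$
where $L(\cdot\to\cdot)$ is the maximal gain between two points. For fixed $z$, both of these gains have the law of $L_T-|z|^2/(2T)$. Moreover $|z|\le T$ outside an event of negligible probability. So \eqref{conc} and a union bound over $z$ yield $m(2T-2)\le2m(T)+CT^{7\eps/8}$ for large $T$. Writing $s=T-2$ and iterating,
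$$
gs=\lim_{j\to\infty}2^{-j}m(2^js+2)\le m(s+2)+C's^{7\eps/8}.
$$
With \eqref{conc}, this proves the bound on $|L_T-gT|$. The variance bound follows, because $\E L_T^4=O(T^4)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{trunc}]
Consider the polygonal paths from $O$ to $(n,0)$ with vertices in $N$. Write $R$ for the sum of the marks and $\mathcal E$ for the energy of such a path. Drop the energy of the last segment. The Mecke formula \cite{LP} then gives, for $C$ large,
\begin{equation}
\label{first}
\E\sum_{\rm paths}e^{3R/4-\mathcal E/2}\le e^{Cn}\sum_{j\ge0}\Big(4\int_0^\infty(4\pi t)^{d/2}e^{-Ct}dt\Big)^j\le2e^{Cn}.
\end{equation}
The same computation applies to any endpoints. It shows that maximizers exist, and that passage values have finite exponential moments of order $3/4$. The geodesic $\gamma_n$ has a nonnegative gain, so its energy is at most $R_n$ and the first claim follows from \eqref{first}. As $\max|\gamma_n|^2\le2nR_n$, the probability that $\max|\gamma_n|>2n^2$ is negligible.

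Suppose that $k=\lceil\log n\rceil\ge3$ consecutive vertices of $\gamma_n$ lie in one slot. Let $R'$ be the sum of the marks of the $k-2$ inner ones, and $\mathcal E'$ the energy of this piece minus that of its chord. Optimality gives $e^{(R'-\mathcal E')/2}\ge1$. If the successive durations are $\tau_1,\dots,\tau_{k-1}\le1$, the integral of $e^{-\mathcal E'/2}$ over the inner positions equals
$$
\Big(4\pi\sum_i\tau_i\Big)^{-d/2}\prod_i(4\pi\tau_i)^{d/2}\le(4\pi)^{d(k-2)/2}.
$$
By the Mecke formula, the expected number of $k$-tuples in a common slot, with $R'\ge\mathcal E'$ and with both ends in $\{|x|\le2n^2\}$, is therefore at most $n^{4d+1}C^k/k!$. This is negligible.
\end{proof}

\begin{proof}[Proof of Lemma \ref{prop}]
(A) The path $\gamma-f$ has the endpoints of $\gamma$, and it meets in $\omega^f$ the marks that $\gamma$ meets in $\omega$. Hence $F(\omega^f)\ge F(\omega)+\langle\gamma,f\rangle-\|f\|^2/2$.

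(B) No point of $N$ has an integer abscissa. So the supremum defining $F$ is unchanged if paths must have rational positions at those ends of $J$ that are not ends of $I$. Given the configuration outside $J$, $F$ is thus an increasing limit of passage values over $J$. We conclude by monotone convergence.

(C) Ehrhard's inequality \cite{E} implies that a convex function of a Gaussian vector has the property stated in (C). This property says that the quantile function, composed with the Gaussian distribution function, is convex. It is therefore stable under convergence in law. A Gumbel variable is a limit in law of normalized maxima of independent Gaussian variables. Hence convex nondecreasing functions of finitely many independent Gumbel variables also have the property.

Now keep only the points of $N$ in a bounded box, and cut this box into small cubes of volume $V$, each lying over one slot. Replace the content of each cube by a single point at its centre, carrying the largest mark in the cube, or $0$ if the cube is empty. The new marks are independent, with the law of $(\Gamma+\log V)_+$ for a Gumbel variable $\Gamma$. The new passage value is a convex nondecreasing function of them. It converges a.s.\ to $F$ when the cubes shrink and the box then grows.

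(D) We use the splitting argument of van den Berg and Kesten \cite{BK}. On $S_B$, the sum $F(\omega^f)+F(\omega')$ equals the supremum $\Sigma$ of the total value of a pair of paths $(\pi_1,\pi_2)$ such that $|\pi_1+f-\pi_2|>2$ on $B$. Here $\pi_1+f$ collects its marks in $\omega$, and $\pi_2$ in $\omega'$. By monotone convergence we may restrict $\Sigma$ to paths whose positions and speeds are bounded by a constant. The relevant region above $J\cap B$ can then be cut into finitely many cubes, none of which meets both $\pi_1+f$ and $\pi_2$ for an allowed pair.

In one cube after another, replace the content of $\omega'$ by an independent copy. Given everything outside the current cube, $\Sigma=\max(\Sigma_1,\Sigma_2)$, where $\Sigma_1$ is the supremum over the pairs in which $\pi_2$ avoids the cube and $\Sigma_2$ that over the other pairs. These are increasing functions of the content of the cube in $\omega$ and in $\omega'$ respectively. The replacement keeps their laws and makes them independent. By the Harris--FKG inequality \cite{LP}, it can only decrease $\P(\Sigma\le x)$, for every $x$. After all the replacements, $\Sigma\le F(\omega^f)+F(\omega'')$.

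(E) Extend the marks to negative values, with intensity $e^{-w}dw$ on $\R$, and ignore the points with negative marks. Adding $\log j$ to all the marks produces a superposition of $j$ independent copies of $\omega$. Over one slot, this operation increases $F$ by at most $k\log j$. Hence
$$
\tfrac12\le\P\big(F\le\varphi(0)\big)\le\P\big(F\le\varphi(0)+k\log j\big)^j .
$$
Since $\E F\ge\varphi(0)$, we get $\P(F-\E F>k\log j)\le1/j$ for all integers $j\ge1$. So $\P(F-\E F>kx)\le2e^{-x}$ for $x\ge0$, and $\E e^{(F-\E F)/(4k)}\le5/3<e$.
\end{proof}

\subsection{Proof of the key lemma}
\label{s22}

We fix the parameters
$$
\delta=\eps/2,\qquad u=\log d,\qquad K=\lceil2/\delta\rceil,\qquad D=u^5\delta^{-3},
$$
and we let $\eta$ be the power of $1/2$ with $\delta^2/(2u^3)<\eta\le\delta^2/u^3$. In this section, ``for large $d$'' refers to a threshold depending only on $\alpha$. Because $\alpha<1/5$, we have for large $d$
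\begin{equation}
\label{param}
D\le\delta^2d/1024\qquad\mbox{and}\qquad u^2\le\delta d/32 .
\end{equation}

Let $J_1,J_2$ be nonoverlapping intervals of length at most $\ell$. H\"older's inequality gives $\log\E^{J_2}\exp(\lambda\E^{J_1}F)\le\E^{J_1}\log\E^{J_2}e^{\lambda F}$. Using (B) twice, we obtain
\begin{equation}
\label{tensor}
\log\E^{J_1\cup J_2}e^{\lambda F}\le\lambda\E^{J_1\cup J_2}F+2\Psi_\ell(\lambda).
\end{equation}
In particular $\Psi_{2n}\le2\Psi_n$. The next lemma recovers this factor $2$ at the price of a very small decrease of $\lambda$.

\begin{lemma}
\label{step}
Let $d$ be large, $n\ge2^K/\eta$ a power of $2$, $\beta\in(0,1]$ and $\lambda=\beta/(1+\delta)$. If $\Psi_n(\beta)\le2D$, then
$$
\Psi_n(\lambda)\le D/2+4\,\Psi_{n/2^K}(\lambda).
$$
\end{lemma}

\begin{proof}[Proof of Lemma \ref{key}]
Let $2^{j_0}=2^K/\eta$ and $\lambda_j=2^{-j_0}\sigma^{-1}(1+\delta)^{-j}$. We claim that $\Psi_{2^j}(\lambda_j)\le D$ for all $j\ge0$. For $j\le j_0$ this follows from (E), \eqref{quad} and \eqref{tensor}. For $j>j_0$, the induction hypothesis gives $\Psi_{2^j}(\lambda_{j-1})\le2D$. With \eqref{quad}, it also gives
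$$
\Psi_{2^{j-K}}(\lambda_j)\le(1+\delta)^{-2K}D\le D/16 .
$$
Lemma \ref{step} then yields $\Psi_{2^j}(\lambda_j)\le3D/4$, and the claim is proved. By \eqref{quad}, $\Psi_{2^j}(\lambda_j/\sqrt D)\le1$. Since $\log_2(1+\delta)\le3\eps/4$ and $\Psi_n(\lambda)$ is nondecreasing in $n$ and $\lambda$, the lemma follows.
\end{proof}

The rest of the section proves Lemma \ref{step}. Fix a passage value $F$ over an interval $I$ of length at most $n$, normalized so that $\E F=0$. Put $\theta=\lambda/2$. For a union of slots $J\subset I$, let $(\omega,\omega')$ be $J$-coupled, with paths $\gamma$ and $\gamma'$, and set
$$
G=e^{\theta F(\omega)},\qquad G'=e^{\theta F(\omega')},\qquad M(J)=\E[GG']=\big\|\E^{I\setminus J}G\big\|_2^2 .
$$
The function $M$ increases from $M(\emptyset)=(\E G)^2\ge1$ to $M(I)=\E e^{\lambda F}$. We shall compare these two values by emptying $J$ little by little.

Let $v$ be uniform on the unit sphere of $\R^d$ and independent of $(\omega,\omega',\gamma,\gamma')$. Let $\P_J$ be the probability with density $GG'/M(J)$, and $\E_J$ its expectation. For a real function $h$, the map $t\mapsto h(t)v$ is denoted by $hv$. The following estimate is the place where the dimension is used.

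\begin{lemma}
\label{proj}
Let $h:I\to\R$ be continuous, piecewise linear and zero at the ends of $I$, with $\|h\|\le1$. For all $J$ and all $|b|\le u$,
$$
\E_J\exp\big(b\sqrt\beta\,\langle\gamma,hv\rangle\big)\le\exp\big((1+\delta/4)\,b^2/2\big).
$$
In particular, $\P_J\big(\sqrt\beta\,|\langle\gamma,hv\rangle|>x\big)\le2e^{u^2-ux}$ for $x\ge0$.
\end{lemma}

\begin{proof}
Write $\langle\gamma,hv\rangle=X\cdot v$, with $X=\int h'\,d\gamma\in\R^d$. By \eqref{subg}, $\Q_\beta[e^{X\cdot y}]\le e^{|y|^2/(2\beta)}$ for all $y\in\R^d$. Averaging over a Gaussian $y$ gives
$$
\Q_\beta\big[e^{s\beta|X|^2}\big]\le(1-2s)^{-d/2}\qquad(0\le s<1/2).
$$
We know that $\E e^{sF}\le e^{2D}$ for $0\le s\le\beta$. So, for any $Y\ge0$ depending on $(\omega,\gamma)$, two applications of the Cauchy--Schwarz inequality give
$$
\E_JY\le\|G'\|_2\|GY\|_2\le e^{D}\big(\E[e^{\beta F}Y^4]\;\E e^{(2\lambda-\beta)F}\big)^{1/4}\le e^{2D}\,\Q_\beta[Y^4]^{1/4}.
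$$
Take $Y=e^{s\beta|X|^2}$ with $s=\delta/64$. By \eqref{param},
$$
\log\E_Je^{s\beta|X|^2}\le2D-\tfrac d8\log(1-8s)\le2D+sd(1+8s)\le sd(1+\delta/4).
$$
Under $\P_J$ the vector $v$ is still uniform and independent of $X$, and the average of $e^{y\cdot v}$ over the sphere is at most $e^{|y|^2/(2d)}$. The expectation in the statement is thus at most $\E_Je^{b^2\beta|X|^2/(2d)}$. Since $b^2/(2d)\le s$ by \eqref{param}, Jensen's inequality gives the first claim. For the second one, take $b=\pm u$.
\end{proof}

For $r$ a power of $2$ with $\eta r\ge1$, an \textit{$r$-block} is the intersection of $I$ with an interval $[j\eta r,(j+1)\eta r]$, $j\in\Z$. We say that $J$ is \textit{$r$-spread} if it contains three slots whose left ends are at mutual distances at least $r$.

\begin{lemma}
\label{remove}
For large $d$, if $J$ is $r$-spread, there is an $r$-block $B$ containing a slot of $J$ such that $M(J)\le d^2M(J\setminus B)$.
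\end{lemma}

\begin{proof}[Proof of Lemma \ref{step}]
Start from $J=I$ and take successively $r=n/2,n/4,\dots,n/2^K$. At each stage, apply Lemma \ref{remove} until $J$ is no longer $r$-spread. Then $J$ is covered by two intervals of length $r$. At the beginning of that stage it was covered by two intervals of length $2r$, so the stage removes at most $6/\eta$ blocks.

The final set is contained in two nonoverlapping intervals $J_1,J_2\subset I$ of length at most $\ell=n/2^K$, and
$$
\log M(I)\le12uK/\eta+\log M(J_1\cup J_2).
$$
By \eqref{tensor} and Jensen's inequality, $(\E^{J_1\cup J_2}G^2)^{1/2}\le e^{\Psi_\ell(\lambda)}\E^{J_1\cup J_2}G$. Minkowski's inequality then gives $M(J_1\cup J_2)\le e^{2\Psi_\ell(\lambda)}M(\emptyset)$. On the other hand, by \eqref{quad},
$$
\log M(I)-\log M(\emptyset)=\psi(\lambda)-2\psi(\lambda/2)\ge\psi(\lambda)/2 .
$$
Hence $\psi(\lambda)\le24uK/\eta+4\Psi_\ell(\lambda)$. Finally $24uK/\eta\le144u^4\delta^{-3}\le D/2$ for large $d$.
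\end{proof}

Only Lemma \ref{remove} remains. Three abscissas are needed in it because the boundary condition is arbitrary: a path is localized only up to the addition of an affine function.

\begin{proof}[Proof of Lemma \ref{remove}]
Let $t_1<t_2<t_3$ be the left ends of the three slots, and $B_1,B_2,B_3$ the $r$-blocks containing these slots. Let $h\ge0$ vanish outside $[t_1,t_3]$ and be linear on $[t_1,t_2]$ and on $[t_2,t_3]$, with $\|h\|=1$. Its slopes are at most $r^{-1/2}$ in absolute value. We use the shear
$$
f=a\,hv,\qquad a=\lambda^{-1/2}\ge1 .
$$
Let $\tilde\gamma,\tilde\gamma'$ be the paths of $\omega^f,(\omega')^f$, and let $\tilde G,\tilde G'$ be the corresponding values of $e^{\theta F}$. Put $Z=\langle\gamma,hv\rangle$, and define $Z',\tilde Z,\tilde Z'$ in the same way from the three other paths.

\medskip
\noindent\textit{Step 1: the shear moves the path.} Let
$$
S=\big\{\langle\tilde\gamma+f-\gamma',hv\rangle>\delta a/8\big\}=\big\{\tilde Z+a-Z'>\delta a/8\big\},
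$$
and let $S'=\{\tilde Z'+a-Z>\delta a/8\}$ be the symmetric event. Outside $S\cup S'$, the quantity $Z+Z'-\tilde Z-\tilde Z'-2a+\delta a/4$ is nonnegative. Since $\theta a^2=1/2$,
\begin{align*}
\E\big[GG'\ind_{(S\cup S')^c}\big]
&\le e^{-1+\delta/8}\,\E\big[Ge^{\theta aZ}\,G'e^{\theta aZ'}\,e^{-\theta a(\tilde Z+\tilde Z')}\big]\\
&\le e^{-1/2+\delta/8}\,\E\big[\tilde G\tilde G'e^{-\theta a(\tilde Z+\tilde Z')}\big]
=e^{-1/2+\delta/8}M(J)\,\E_Je^{-\theta a(Z+Z')}.
\end{align*}
The second inequality is (A), applied to each of the two configurations. The equality holds because, given $v$, the sheared pair is again $J$-coupled. By the Cauchy--Schwarz inequality and Lemma \ref{proj} with $b=-\sqrt{\lambda/\beta}$,
$$
\E_Je^{-\theta a(Z+Z')}\le\E_Je^{-\sqrt\lambda Z}\le\exp\Big(\frac{1+\delta/4}{2(1+\delta)}\Big)\le e^{1/2-\delta/4}.
$$
Thus $\P_J(S\cup S')\ge1-e^{-\delta/8}$, and by symmetry $\P_J(S)\ge\delta/20$.

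We now replace the weight $G$ by $\tilde G$. By Lemma \ref{proj}, $\P_J(\theta aZ<-u)\le2e^{-u^2}$. Using (A) once more, we obtain for large $d$
\begin{equation}
\label{moved}
\E[\tilde GG'\ind_S]\ge\E\big[GG'e^{\theta aZ-1/4}\ind_S\big]\ge e^{-u-1/4}\Big(\frac\delta{20}-2e^{-u^2}\Big)M(J)\ge\frac{\delta}{30d}M(J).
\end{equation}

\medskip
\noindent\textit{Step 2: the paths oscillate little in the blocks.} For a continuous function $y:I\to\R$, let $y^*=(y(t_3)-y(t_1))/(t_3-t_1)$ and
$$
\osc(y)=\max_{i\le3}\ \sup_{s,t\in B_i}\big|y(t)-y(s)-(t-s)y^*\big| .
$$
A path $\pi$ is \textit{regular} if $\osc(v\cdot\pi)\le100\,ua\sqrt{\eta r}$.

For $y=v\cdot\gamma$, the quantity inside the absolute value is of the form $\langle\gamma,h_{s,t}v\rangle$, where $h_{s,t}$ vanishes at the ends of $I$ and $\|h_{s,t}\|\le2\sqrt{|t-s|}$. For $q\ge0$, cut each $B_i$ into $2^q$ equal pieces. By Lemma \ref{proj}, for each piece $[s,t]$ this quantity exceeds $4u(q+1)\sqrt{2^{-q}\eta r/\beta}$ in absolute value with $\P_J$-probability at most $2e^{-u^2(2q+1)}$. If this never happens, dyadic chaining shows that $\gamma$ is regular, because $8\sum_q(q+1)2^{-q/2}<100$. Hence, for large $d$,
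$$
\P_J(\gamma\mbox{ is not regular})\le7e^{-u^2}.
$$

We transfer this bound to the weight $\tilde GG'$. Fix $v$. Let $\phi$ and $\phi_v$ be the conditional expectations of $G$ and of $G\ind_{\{\gamma\text{ is not regular}\}}$ given the configuration above $J$. As $0\le\phi_v\le\phi$,
$$
\|\phi_v\|_2^2\le\E[\phi_v\phi]=M(J)\,\P_J(\gamma\mbox{ is not regular}\mid v).
$$
Given $v$, the expectation of $\tilde GG'$ on the event that $\tilde\gamma$ is not regular is $\E[\phi_v(\omega^f)\phi(\omega)]$. On the event that $\gamma'$ is not regular, it is $\E[\phi(\omega^f)\phi_v(\omega)]$. Both are at most $\|\phi_v\|_2\|\phi\|_2$. Averaging over $v$,
\begin{equation}
\label{irreg}
\E\big[\tilde GG'\ind_{\{\tilde\gamma\text{ or }\gamma'\text{ is not regular}\}}\big]\le6e^{-u^2/2}M(J).
\end{equation}

\medskip
\noindent\textit{Step 3: the paths are apart throughout a block.} Suppose that $S$ occurs and that $\tilde\gamma$ and $\gamma'$ are regular. Put $y=v\cdot(\tilde\gamma+f-\gamma')$. Since $\osc(ah)\le a\eta\sqrt r$, we have $\osc(y)\le201\,ua\sqrt{\eta r}$. Choose $i$ for which $|y(t_i)|$ is largest. Then $|y^*|\le|y(t_i)|/r$ and
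$$
\delta a/8<\int h'\,dy\le4|y(t_i)|/\sqrt r .
$$
Recall that $u\sqrt\eta\le\delta/\sqrt u$ and $\delta\sqrt r\ge\delta/\sqrt\eta\ge u^{3/2}$. For large $d$ and all $t\in B_i$, it follows that
$$
|y(t)|\ge(1-\eta)|y(t_i)|-\osc(y)\ge\delta a\sqrt r\Big(\frac{1-\eta}{32}-\frac{201}{\sqrt u}\Big)>2 .
$$
So the event $S_{B_i}$ of property (D) occurs.

By \eqref{moved} and \eqref{irreg}, for large $d$ one of the three blocks, say $B$, satisfies $\E[\tilde GG'\ind_{S_B}]\ge d^{-2}M(J)$. For each $v$, property (D) and the Cauchy--Schwarz inequality bound the corresponding conditional expectation by
$$
\E\big[\E^{I\setminus J'}\tilde G\ \E^{I\setminus J'}G\big]\le M(J'),\qquad J'=J\setminus B .
$$
This proves Lemma \ref{remove}, and with it Lemma \ref{key} and Theorem \ref{th1}.
\end{proof}

\section{The KPZ equation with noise of arbitrary strength}
\label{s3}

We now replace the Poisson points by a Gaussian noise, and the geodesic by a polymer. Let $\kappa\ge0$ be a smooth function supported in the unit ball of $\R^d$, and let $W$ be space-time white noise convolved with $\kappa$ in the space variable. Let $U$ solve the It\^o equation
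$$
\partial_tU=\tfrac12\Delta U+UW,\qquad U(0,\cdot)=\nu,
$$
where $\nu$ is a deterministic nonzero positive measure that integrates all Gaussian densities. Then $\log U$ is the Cole--Hopf solution of the KPZ equation.

For a path $\pi$ on $I$, put $W_I(\pi)=\int_IW(t,\pi(t))\,dt-|I|\,\|\kappa\|_2^2/2$. The \textit{polymer} from $O$ to $(n,0)$ is the Brownian bridge reweighted by $e^{W_{[0,n]}(\pi)}$. In the next statement, $\P$ averages over both the noise and the polymer.

\begin{theorem}
\label{thKPZ}
Let $\alpha\in(0,1/5)$, $d\ge d_0(\alpha)$ and $\eps=d^{-\alpha}$. For every $\kappa$ there are $c,C>0$ such that, for all $\nu$, all $x\in\R^d$ and all integers $n\ge1$,
$$
\E\exp\Big(c\,n^{-\eps}\big|\log U(n,x)-\E\log U(n,x)\big|\Big)\le C .
$$
The polymer $\gamma$ from $O$ to $(n,0)$ satisfies $\P(\max|\gamma|>s\,n^{(1+\eps)/2})\le Ce^{-cs^2}$ for all $s\ge0$.
\end{theorem}

\noindent
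The threshold $d_0$ does not depend on $\kappa$. The theorem therefore covers the strong disorder phase, which is reached when $\kappa$ is multiplied by a large constant \cite{MSZ}.

\begin{proof}
A passage value over $I$ is now a variable
$$
F=\log\int\Phi(dx,dy)\;\mathbf E_{x\to y}\big[e^{W_I(\pi)}\big],
$$
where $\Phi$ is a finite nonzero measure and $\mathbf E_{x\to y}$ refers to the Brownian bridge on $I$. The path of a realization $\omega$ of the noise is sampled from the associated Gibbs measure, and different paths are sampled independently given the noises. The sheared noise is $W(t,x+f(t))$. By the Feynman--Kac formula, $\log U(n,x)$ is a passage value. In view of Lemma \ref{key}, \eqref{lower} and \eqref{wander}, it is enough to check (A)--(E).

(A) For $\theta=1$ there is equality, by the Cameron--Martin formula. Jensen's inequality gives the case $\theta<1$.

(B) Given the noise outside $J$, the Markov property of bridges shows that $F$ is a passage value over $J$.

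(C) Expand the white noise in an orthonormal basis, and let $e^{F_j}$ be the conditional expectation of $e^F$ given the first $j$ coordinates. Then $F_j\to F$ a.s. Moreover $F_j$ is the logarithm of an integral of exponentials of affine functions of these coordinates. It is therefore convex, and Ehrhard's inequality applies as before.

(E) Over one slot, each $F_j$ is Lipschitz with constant $\|\kappa\|_2$. By Gaussian concentration we can take $\sigma=\max(1,\|\kappa\|_2)$.

(D) Let $P$ be the probability of $S_B$ given the noises. Since $P\le P^\theta$, the left side of (D) is at most $\E[(e^{F(\omega^f)+F(\omega')}P)^\theta]$. Condition on both noises outside $A=J\cap B$. Then
$$
e^{F(\omega^f)+F(\omega')}P=\int e^{W_A(\pi_1+f)+W_A(\pi_2)}\,\mu(d\pi_1,d\pi_2)
$$
for a finite measure $\mu$ carried by the pairs with $|\pi_1+f-\pi_2|>2$ on $B$. Replace $W_A(\pi_2)$ by an independent copy. For each such pair the exponent keeps its mean and variance, since its two terms were already independent. The covariance between two different pairs can only decrease, since $\kappa\ge0$. Kahane's inequality \cite{Ka} states that such a change can only increase the expectation of a concave function of the integral. Applying it to $z\mapsto z^\theta$, and then dropping the constraint on the pairs, we obtain (D).
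\end{proof}

\section{There is no wide excursion in the geodesic tree}
\label{s4}

We return to the PPP. By uniqueness, the geodesics from $O$ to the points of $N$ with positive abscissa form a tree rooted at $O$. An infinite branch $\gamma$ of this tree has \textit{slope} $w\in\R^d$ if it is defined on $[0,\infty)$ and $\gamma(t)/t\to w$. Newman's straightness argument \cite{N}, combined with Theorem \ref{th1}, shows that all such branches are almost diffusive.

\begin{theorem}
\label{thtree}
Let $d$ and $\eps$ be as in Theorem \ref{th1}. A.s., for all $w\in\R^d$ simultaneously, the geodesic tree has an infinite branch with slope $w$, and each such branch satisfies
$$
|\gamma(t)-tw|=O\big(t^{(1+\eps)/2}\big).
$$
\end{theorem}

\begin{proof}
Put $\varrho=(1+\eps)/2<1$. Call a point $(T,x)$ \textit{bad} if its geodesic from $O$ has no vertex with abscissa in $[T/4,T/2]$, or if $|\gamma(t)-tx/T|>T^\varrho$ for some $t$. A linear shear preserves the law of $N$ and maps geodesics to geodesics, so the probability of being bad does not depend on $x$.

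This probability is negligible. Indeed, by Theorem \ref{th1} we may assume that $\max|\gamma_T|\le T^\varrho$, and that the geodesic from $(5T/16,0)$ to $(7T/16,0)$ gains at least $gT/16$. Connecting $\gamma_T(T/4)$ and $\gamma_T(T/2)$ to the latter by segments costs at most $16T^{\eps}$. For large $T$, the gain of $\gamma_T$ over $[T/4,T/2]$ is thus positive, so $\gamma_T$ has a vertex there. By the Mecke formula, $N$ has a.s.\ finitely many bad points with $T\ge1$ and $|x|\le T^2$.

Fix $A>0$, and let $(T,x)\in N$ with $|x|\le AT$ and $T$ large. On its geodesic $\gamma$, go back through vertices with abscissas $T=T_0>T_1>\cdots$ such that $T_{i+1}\in[T_i/4,T_i/2]$. This is possible as long as the current vertex is not bad, and then
$$
\big|\gamma(t)/t-\gamma(T_i)/T_i\big|\le4T_i^{\varrho-1}\qquad(T_{i+1}\le t\le T_i).
$$
These errors are dominated by a geometric series. By induction, there is a random $T_*$, depending on $A$ but not on $(T,x)$, such that the vertices with $T_i\ge T_*$ satisfy $|\gamma(T_i)|\le(A+1)T_i\le T_i^2$ and are not bad. Therefore
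\begin{equation}
\label{straight}
\big|\gamma(t)/t-x/T\big|\le Ct^{\varrho-1}\qquad(T_*\le t\le T).
\end{equation}
Letting $(T,x)$ go to infinity along a branch with slope $w$, where $|w|<A$, proves the announced bound.

For the existence, choose points $(T,x)\in N$ with $T\to\infty$ and $x/T\to w$. For every $s\ge T_*$, all but finitely many of their geodesics have a vertex in the bounded set $\{(t,y):s\le t\le4s,\ |y|\le(A+1)t\}$. A diagonal extraction gives an infinite branch, which has slope $w$ by \eqref{straight}.
\end{proof}

\section{A final remark}

Our results are upper bounds, and the threshold $d_0$ given by the proof is very large. They do not decide whether $\chi$ vanishes in some finite dimension, and the power $1/5$ is presumably not optimal. It arises as follows. We remove about $\delta^{-2}$ blocks at each of about $\delta^{-1}$ scales, so $D$ is of order $\delta^{-3}$ up to logarithms, while Lemma \ref{proj} requires $D$ to be smaller than $\delta^2d$. Reaching the order $1/d$ would need a new idea at both places.

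Exact invariance under shears enters through (A), and it is not available on the lattice. It would be interesting to find a substitute for it, and so prove that $\chi\to0$ for first passage percolation on $\Z^d$.

\end{document}
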